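\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\begin{document}
\title{The GOE and GSE Minor Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\small{\sc Abstract.}
The successive minors of a GUE or anti-symmetric GUE matrix give rise to a determinantal process, while the correlations for GOE and GSE minors have been unknown. We compute them. For every rational $\beta>0$, the $r$-point correlation between arbitrary levels of the Gaussian $\beta$ minor process is obtained from an explicit integral over a triangular array. Its dimension depends only on $r$ and $\beta$, and the sizes of the minors occur only as exponents. For the GOE we show that no Pfaffian formula exists. The soft edge limit gives finite-dimensional formulas for multi-time moments of the Airy$_\beta$ line ensemble, the rate at which distant levels decorrelate, and an exact duality between the Airy$_\beta$ and Airy$_{4/\beta}$ point processes for all $\beta>0$.
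\end{quote}

\section{Introduction}

The eigenvalues of the nested principal minors of a Hermitian matrix interlace, and so form a particle system with $k$ particles on level $k$. For the GUE this system is determinantal \cite{JN,OR}. Forrester and Nordenstam \cite{FN}, and independently Defosseux \cite{Def}, proved the analogous result for anti-symmetric GUE matrices. The paper \cite{FN} begins by pointing out that the correlations between minors are unknown for the GOE and GSE, even though each single level is Pfaffian. The purpose of this work is to compute them.

The GOE, GUE and GSE give the cases $\beta=1,2,4$ of the Gaussian $\beta$ minor (or corners) process. Its local limits are now known to exist in the bulk \cite{NV} and at the soft edge \cite{So,GXZ}, where the limit is the Airy$_\beta$ line ensemble (see also \cite{HZ}). The most explicit multi-level description is due to Gorin, Xu and Zhang \cite{GXZ}. They expand joint moments using Dunkl operators, arrive at an infinite series of Brownian functionals, and mention compact expressions for the correlations as a remaining task.

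More is known for a single level. Averaged ratios of characteristic polynomials are treated in \cite{BS,Des,DL}, and the circular ensemble at rational $\beta$ in \cite{Ha,Ok}. In the physics literature, bulk two-point functions under perturbations of finite rank have been derived by supersymmetry \cite{SMS}.

To state our formula put $\theta=\beta/2$, and let $P_k$ be the monic polynomial whose zeros are the points on level $k$. Choose \emph{charges} $d_1,\dots,d_M\in\{1,-\theta\}$. For a triangular array with rows $t^{(1)},\dots,t^{(M)}$ write
\[
\av{f}_j=\sum_{a=1}^j d_af(t^{(j)}_a),\qquad \delta_j\av f=\av f_j-\av f_{j-1}.
\]
In theorem \ref{main} we show that for every $\beta>0$ and $k_1\le\dots\le k_M$,
\begin{equation}\label{i1}
\E\prod_{j=1}^MP_{k_j}(z_j)^{d_j}
=\cI\Big[\exp\Big(\sum_{j=1}^Mz_j\,\delta_j\av t-\tfrac12\av{t^2}_M\Big)\Big].
\end{equation}
Here $\cI$ is an iterated integral of Dixon--Anderson type, constructed in section 3. It has one integration for each row, one for each pair of equal charges, and a first order derivative for each pair of unequal charges. The levels $k_j$ enter only as exponents, and the $z_j$ may lie on either side of the real axis.

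When $\theta=p/q$, a block of $p$ charges $1$ and $q$ charges $-\theta$ is neutral, and differentiating it produces a Stieltjes transform. Thus (\ref{i1}) gives every correlation function of the minor process (theorem \ref{corr}). For the GOE and GSE the $r$-point function needs $r(5r+3)/2$ integrations, whatever the sizes of the minors. This is more involved than a Pfaffian, but we show in section 2 that the GOE minor process is not Pfaffian for a matrix kernel of any size.

In section 5 we take the soft edge limit. Let $a_i(\tau)$ be the limit of $N^{1/6}(\lambda^{(k)}_i-2\sqrt k)$, where $\lambda^{(k)}_i$ is the $i$-th largest point on level $k=\lfloor N-2\tau N^{2/3}\rfloor$, and set
\[
X^\beta_\tau(w)=\sum_{i\ge1}(w-a_i(\tau))^{-2}.
\]
For rational $\beta$, all joint moments of these variables with $\im w>0$ are derivatives of an array integral with a cubic exponent, and these moments determine the limiting correlations. One consequence is that, as $\tau\to\infty$,
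\begin{equation}\label{i2}
\E X^\beta_0(w)X^\beta_\tau(w')=\E X^\beta_0(w)\,\E X^\beta_0(w')+\frac{2}{\beta\tau^2}\,\partial_w\E X^\beta_0(w)\,\partial_{w'}\E X^\beta_0(w')+O(\tau^{-3}),
\end{equation}
in keeping with the $\tau^{-2}$ law known for $\beta=2$ \cite{AvM}. Another is that for every real $\beta>0$ and $0<\arg w_l<2\pi/3$,
\begin{equation}\label{i3}
\E\prod_{l=1}^rX^\beta_0(w_l)=\big(\theta^{1/3}e^{-\pi i/3}\big)^r\,\E\prod_{l=1}^rX^{4/\beta}_0\big(\theta^{2/3}e^{-2\pi i/3}w_l\big).
\end{equation}
The familiar duality $\beta\leftrightarrow4/\beta$ for moments \cite{DE} passes through a negative matrix size, whereas (\ref{i3}) relates two actual point processes. We do not treat the bulk limit.

Several ideas are borrowed. Acting on Bessel generating functions is the starting point of \cite{GXZ}. The exponents $1$ and $-\theta$ are those of \cite{Des,DL}, and neutral products of them are used at rational $\beta$ in \cite{BH}. Rows are generated as zeros of rational functions as in \cite{FR,FN}. For $\beta=1,2,4$ the arrays play the part of Gelfand--Tsetlin coordinates of a supermatrix \cite{GK}, and the passage from one row to the next is a continuous relative of the deformed difference operators of \cite{HLNR}.

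\section{The minor process}

\subsection{Absence of a Pfaffian structure}
Let $\lambda^{(N)}$ have probability density function (PDF) proportional to $|\Delta(\lambda)|^\beta\prod_ie^{-\theta\lambda_i^2/2}$, where $\Delta$ is the Vandermonde product. Given levels $k,\dots,N$, let $\lambda^{(k-1)}$ consist of the zeros of $\sum_iv_i/(u-\lambda_i^{(k)})$, where $v$ is an independent Dirichlet$(\theta,\dots,\theta)$ vector. These laws are consistent in $N$. For $\beta=1,2,4$ they describe the minors of the GOE, GUE and GSE \cite{FR,GXZ}. By the Dixon--Anderson integral, $x=\lambda^{(k)}$ and $y=\lambda^{(k+1)}$ have joint PDF proportional to
\begin{equation}\label{two}
|\Delta(x)\Delta(y)|\prod_{i,j}|x_i-y_j|^{\theta-1}\prod_je^{-\theta y_j^2/2}
\end{equation}
on the interlacing region.

\begin{prop}
Suppose $\beta$ is not an even integer, and let $k>m$. There is no $m\times m$ matrix kernel $K$ such that the correlations of levels $k$ and $k+1$ equal ${\rm Pf}[K(\xi_i,\xi_j)]$ almost everywhere.
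\end{prop}

\begin{proof}
The correlation of all $2k+1$ points is proportional to (\ref{two}). Confine the points to disjoint intervals in interlacing order, and let $y$ be the largest. Fix the other points of level $k+1$, and let each $x_i$ run through $L$ values. By Fubini's theorem this can be done so that the Pfaffian formula holds for all $L^k$ choices and almost every $y$.

Each term of the Pfaffian has at most $m$ factors involving $y$. So the resulting $L^k$ functions of $y$ span a space of dimension $O(L^m)$. Up to constants and a common factor, these functions are $\prod_i(y-x_i)^{\theta-1}$. As $\theta$ is not an integer they have distinct monodromy characters, and hence are linearly independent. This is a contradiction for large $L$.
\end{proof}

In particular levels $3$ and $4$ of the GOE do not form a Pfaffian process. The argument leaves the corresponding question for the GSE open.

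\subsection{Bessel functions}
Write $\tr\lambda$ for the sum of the entries of $\lambda$, and $\|\lambda\|$ for their largest modulus. The multivariate Bessel function is
\begin{equation}\label{bes}
B_k(\lambda;x)=\E\Big[\exp\Big(\theta\sum_{i=1}^kx_i(\tr\lambda^{(i)}-\tr\lambda^{(i-1)})\Big)\,\Big|\,\lambda^{(k)}=\lambda\Big].
\end{equation}
We use the following standard facts (see \cite{OO,GK} and \cite[\S3]{GXZ}). The function $B_k$ is entire, symmetric in each set of variables, and satisfies $B_k(\lambda;x)=B_k(x;\lambda)$. For every symmetric polynomial $f$,
\begin{equation}\label{dunkl}
f(D_1,\dots,D_k)B_k(\lambda;x)=f(\lambda)B_k(\lambda;x),\qquad
D_i=\frac1\theta\frac\partial{\partial x_i}+\sum_{l\ne i}\frac{1-s_{il}}{x_i-x_l},
\end{equation}
where $s_{il}$ exchanges $x_i$ and $x_l$. Finally, $\E B_k(\lambda^{(k)};x)=\exp(\theta\sum_ix_i^2/2)$. Since $\tr\lambda^{(k)}-\tr\lambda^{(k-1)}=\sum_iv_i\lambda^{(k)}_i$, we also have for real $\lambda$
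\begin{equation}\label{bb}
|B_k(\lambda;x)|\le\exp\Big(\theta\|\lambda\|\sum_i|\re x_i|\Big).
\end{equation}

For real $\alpha$ and a ray $\arg\nu=\psi$ define
\[
\int f(\nu)\,m_\alpha(d\nu)=\frac{(-1)^n}{\Gamma(\alpha+n)}\int_0^{\infty e^{i\psi}}\nu^{\alpha+n-1}f^{(n)}(\nu)\,d\nu,
\]
where $n\ge0$ is any integer with $\alpha+n>0$. For $\alpha=-1$ this equals $-f'(0)$, which we take as the meaning of $m_{-1}$ when $f$ is defined only near $0$. We have
\begin{equation}\label{gam}
\int e^{-z\nu}\,m_\alpha(d\nu)=z^{-\alpha},\qquad|\arg z+\psi|<\pi/2 .
\end{equation}

Consider finitely many points $t_a$ carrying real charges $d_a$, and put $\av f=\sum_ad_af(t_a)$. Given $d\in\{1,-\theta\}$ and parameters $\nu_a$, define $\zeta_a$, $\av f'$ and $\alpha_a$ by
\begin{equation}\label{prime}
1+\frac1d\sum_a\frac{\nu_a}{u-t_a}=\prod_a\frac{u-\zeta_a}{u-t_a},\qquad
\av f'=\av f+d\sum_a\big(f(\zeta_a)-f(t_a)\big),\qquad\alpha_a=\frac{d\,d_a}\theta .
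\end{equation}
If $G$ is a function of such sums $\av f$, let $G'$ be the same function of the $\av f'$. We shall study
\begin{equation}\label{T}
\int e^{-z\sum_a\nu_a}\,G'\prod_am_{\alpha_a}(d\nu_a).
\end{equation}
The ray has direction $\sgn\re z$ if $d=1$, and has $\psi=-\frac\pi2\sgn\im z$ if $d=-\theta$.

Give each of the variables $x_1,\dots,x_k$ the charge $-\theta$. On symmetric functions of $x$ define
\[
O^1_z=\prod_{i=1}^k(z-D_i),\qquad
O^{-\theta}_zg(x)=\int e^{-z\sum_i\nu_i}g(\zeta)\prod_{i=1}^km_\theta(d\nu_i),
\]
with $\zeta$ given by (\ref{prime}) for $t=x$ and $d=-\theta$. The second operator is visibly an instance of (\ref{T}). So is the first.

\begin{lemma}\label{ferm}
Let $g$ be a symmetric polynomial, or let $g=\exp\av f$ with $f$ holomorphic near the distinct points $x_i$. Then $O^1_zg$ is given by (\ref{T}) with $d=1$.
\end{lemma}

\begin{proof}
The exponentials are generating functions for the symmetric polynomials, so take $g=\exp\av f$. Since every $\alpha_i=-1$, it suffices to show that $\prod_{i\in I}D_i\,g=\prod_{i\in I}\partial_{\nu_i}\exp\av f'$ at $\nu=0$ for each set $I$. We have
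\[
\av f'-\av f=-\frac1{2\pi i}\oint f'(u)\log\Big(1+\sum_i\frac{\nu_i}{u-x_i}\Big)du .
\]
The coefficient of $\prod_{i\in J}\nu_i$ here is $c_J=(-1)^{|J|}(|J|-1)!\,f'[x_J]$, the bracket denoting a divided difference. The required derivative is therefore $g\sum_\pi\prod_{J\in\pi}c_J$, summed over the set partitions $\pi$ of $I$.

Apply $D_i$, with $i\notin I$, to this expression. The derivative adjoins the block $\{i\}$. The exchanges with the elements of a block $J$ replace $c_J$ by
\[
\sum_{l\in J}\frac{c_J-c_{(J\setminus\{l\})\cup\{i\}}}{x_i-x_l}=c_{J\cup\{i\}}.
\]
This is the expression for $I\cup\{i\}$, and the result follows by induction.
\end{proof}

The case $d=-\theta$ of the next lemma is a form of the known law of a rank one perturbation \cite{FR}. We include a proof. Powers of $z-\lambda_i$ take their principal values, and this also defines $P_k(z)^{-\theta}$.

\begin{lemma}\label{eig}
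For real $\lambda$, and with $\im z\neq0$ if $d=-\theta$, one has $O^d_zB_k(\lambda;\cdot)=\prod_i(z-\lambda_i)^d\,B_k(\lambda;\cdot)$.
\end{lemma}

\begin{proof}
For $d=1$ this is (\ref{dunkl}). For $d=-\theta$, first take $x$ real, $z>k\|\lambda\|$ and $L$ large. Apply (\ref{bes}) to both sides of $B_{k+1}((\lambda,z);(x,L))=B_{k+1}((x,L);(\lambda,z))$ and cancel $e^{\theta Lz}$. This gives
\[
\E\Big[B_k(\lambda';x)\,e^{-\theta L\sum_{i\le k}v_i(z-\lambda_i)}\Big]
=\E\Big[B_k(\lambda;x')\,e^{-\theta z\sum_{i\le k}v_i(L-x_i)}\Big],
\]
where $\lambda'$ and $x'$ are the levels produced below $(\lambda,z)$ and $(x,L)$ by the Dirichlet vector $v$.

Put $v_i=\nu_i/(\theta L)$ for $i\le k$, multiply by $L^{k\theta}$ and let $L\to\infty$. Then $\lambda'\to\lambda$ and $x'\to\zeta$. By interlacing, $\sum_i|x_i'-x_i|=\sum_{i\le k}v_i(L-x_i)$, so (\ref{bb}) bounds both integrands by $Ce^{-c\sum\nu_i}$. The region $v_{k+1}<1/2$ contributes an exponentially small amount. Dominated convergence on the rest, together with (\ref{gam}), gives the identity.

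On a ray $\arg\nu_i=\psi$, the $\zeta_i$ are the eigenvalues of ${\rm diag}(x)+\theta^{-1}e^{i\psi}[\,|\nu_i\nu_l|^{1/2}]$. Consideration of the numerical range shows that
\begin{equation}\label{range}
\zeta_i\in{\rm conv}(x)+e^{i\psi}\Big[0,\ \theta^{-1}\sum_l|\nu_l|\Big].
\end{equation}
By (\ref{bb}), for $|\psi|\le\pi/2$ the integral converges for all complex $x$ when $\re(ze^{i\psi})>k\|\lambda\|\cos\psi$. We may thus continue analytically in $x$ and $z$, while rotating the ray to $\psi=\mp\pi/2$ by Cauchy's theorem in the variable $\sum\nu_i$.
\end{proof}

Both operators take bounded holomorphic functions on a strip $\max|\re x_i|<\epsilon$ continuously to bounded functions on any narrower strip. This follows from (\ref{range}) and from Cauchy's estimates, since a divided difference is an average of derivatives. By (\ref{bb}) the operators can therefore be interchanged with expectations.

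According to (\ref{bes}), averaging $B_k(\lambda^{(k)};x)$ given the higher levels amounts to appending zeros to $x$. Hence for $k_1\le\dots\le k_M$, with $O_j=O^{d_j}_{z_j}$ acting in $k_j$ variables,
\begin{equation}\label{chain}
\E\prod_{j=1}^MP_{k_j}(z_j)^{d_j}=\big(O_1O_2\cdots O_M\,e^{-\av{x^2}/2}\big)(0).
\end{equation}
Here the variables $x_i$ with $i>k_j$ are set to zero before $O_j$ acts. The task is to replace the $k_M$ variables in this formula by $M$ variables.

\section{Integrals over charged arrays}

Fix charges $d_1,\dots,d_M\in\{1,-\theta\}$. Functions of a row are always taken to be symmetric in entries of equal charge. We describe the passage from $t=t^{(j-1)}$ to $t'=t^{(j)}$.

Put $d=d_j$ and $\alpha_a=d\,d_a/\theta$. Call an index $a<j$ \emph{like} if $d_a=d$, and let $U$ be the set of the other indices $a<j$. Thus $\alpha_a>0$ for like $a$, and $\alpha_a=-1$ for $a\in U$. We use two rational functions,
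\[
{\rm(I)}\quad R(u)=u+\frac{\nu_0}d+\frac ud\sum_{a=1}^{j-1}\frac{\nu_a}{u-t_a},\qquad\qquad
{\rm(II)}\quad R(u)=u-\gamma+\frac1d\sum_{a=1}^{j-1}\frac{\nu_a}{u-t_a}.
\]
In either case $Q(u)=R(u)\prod_a(u-t_a)$ is monic of degree $j$. When $\nu_U=(\nu_a)_{a\in U}$ vanishes, the $t_a$ with $a\in U$ are zeros of $Q$, and the remaining zeros do not depend on them. Call the data \emph{generic} if these $t_a$ are simple zeros.

For generic data and small $\nu_U$, let $\zeta_a$ be the zero near $t_a$ and put
\[
t'_a=t_a+\frac d{d_a}(\zeta_a-t_a),\qquad a\in U .
\]
The entries of $t'$ of charge $d$ are the remaining zeros of $Q$. Since $\zeta_a-t_a$ is divisible by $\nu_a$,
\begin{equation}\label{mod}
\delta_j\av f\equiv d\Big(\sum_{Q(\zeta)=0}f(\zeta)-\sum_{a<j}f(t_a)\Big)\quad\text{modulo }(\nu_a^2:a\in U).
\end{equation}
For a holomorphic function $F$ of the new row define
\[
\cD F=\prod_{a\in U}\Big(-\frac\partial{\partial\nu_a}\Big)F(t')\Big|_{\nu_U=0}.
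\]
This is integration against $\prod_{a\in U}m_{-1}(d\nu_a)$, and under it (\ref{mod}) may be used as an equality. We call $F$ \emph{regular} if $\cD F$, as a function of $t$ and the remaining parameters, extends holomorphically to non-generic data.

For rule (I), given a level $k_j$ and a number $z_j$, put $\alpha_0=-dk_j-\sum_{a=1}^{j-1}\alpha_a$ and
\[
\cI_jF(t)=\int\cD F\;m_{\alpha_0}(d\nu_0)\prod_{a\ \rm like}m_{\alpha_a}(d\nu_a),
\]
the ray being as in (\ref{T}) with $z=z_j$. With this rule we associate the lines $\ell_1=\R$ and $\ell_{-\theta}=i\R$.

For rule (II) write $h(u)=\re(e^{-\pi i/3}u)$. Choose a line $\ell_1$ on which $\re u$ is constant, directed along $i$, and a line $\ell_{-\theta}$ on which $h$ is a positive constant, directed along $e^{-\pi i/6}$. Put
\[
\cJ_jF(t)=c_d\int_{\ell_d}d\gamma\int\cD F\prod_{a\ \rm like}m_{\alpha_a}(d\nu_a),\qquad
c_1=\frac1{i\sqrt{2\pi}},\quad c_{-\theta}=\sqrt{\frac\theta{2\pi}},
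\]
with the ray $\psi=0$ if $d=1$ and $\psi=-\pi/3$ if $d=-\theta$.

A product $W=\prod_jW_j(t^{(j)})$ is integrated one row at a time,
\[
\cI[W]=\cI_1\big(W_1\,\cI_2(W_2\cdots\cI_M(W_M)\cdots)\big),
\]
and $\cJ[W]$ is defined in the same way.

These are integrals of Selberg type. In rule (I), for example, put $t_0=0$, write the derivatives as residues and change variables to the zeros of $Q$, as in \cite[\S3]{FN}. The measure becomes a constant multiple of the Dixon--Anderson form
\[
\Delta(\zeta)\prod_{a,b}(t_a-\zeta_b)^{\alpha_a-1}\prod_{a<b}(t_a-t_b)^{1-\alpha_a-\alpha_b}\,d\zeta .
\]
The variables $\nu$ are more convenient for estimates.

Let $S_\epsilon$ be the set of rows in which each $t_a$ is at distance less than $\epsilon$ from $\ell_{d_a}$. On the contours of integration, and with $\nu_U=0$, the entries of $t'$ of charge $d$ are the eigenvalues of a sum of two matrices. The first is diagonal, with entries the like $t_a$ together with $0$ or $\gamma$. The second is a real symmetric matrix times the direction of $\ell_d$; it has rank one in case (I), and is a border with entries $\sqrt{-\nu_a/d}$ in case (II). Hence $t\in S_\epsilon$ implies $t'\in S_\epsilon$.

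The two lines cross, so non-generic data cannot be avoided. The next lemma shows that they cause no loss.

\begin{lemma}\label{est}
Let $F$ be regular on $S_{2\epsilon}$, let $t\in S_\epsilon$, and let the parameters lie on their contours. With $t'$ evaluated at $\nu_U=0$,
\[
|\cD F|\le C(1+\|t\|+\|t'\|)^C\sup_{\|s-t'\|<\epsilon}|F(s)| ,
\]
where $C$ depends only on $\epsilon,j,\theta$. In case (I) a bound of the same form holds for each derivative of $\cD F$ in $\nu_0$. Locally uniform limits of regular functions are regular.
\end{lemma}

\begin{proof}
Put $L=1+\|t\|+\|t'\|$. Outside the discs of radius $\eta$ about its zeros, $|Q|\ge\eta^j$. By Rouch\'e's theorem, changing the $\nu$'s by at most $cL^{-j}$ moves the zeros by less than any prescribed constant, provided $c$ is small. Cauchy's estimate thus reduces the bound for derivatives in $\nu_0$ to the bound for $\cD F$ at nearby complex $\nu_0$.

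Replace $t_a$ by $t_a+aw$ for $a\in U$. The data are non-generic for at most $j^2$ values of $w$. So there is a circle about $w=0$, of radius less than $\epsilon/(4j)$, whose distance from these values is at least $c\epsilon$. By regularity and the maximum principle it suffices to bound $\cD F$ on this circle.

There each $t_a+aw$ is at distance at least $c\epsilon$ from the other zeros of $Q$. Hence $F(t')$ is holomorphic in $\nu_U$ on a polydisc of radius $c'L^{-j}$, on which $t'$ stays within $\epsilon$ of its original position. Cauchy's estimate gives the bound. The argument is local, and applying it to differences proves the last statement.
\end{proof}

\section{Correlation functions}

\begin{thm}\label{main}
Let $\beta>0$ and $1\le k_1\le\dots\le k_M$. Suppose $\re z_j\ne0$ if $d_j=1$, and $\im z_j\ne0$ if $d_j=-\theta$. Then
\begin{equation}\label{Z}
\E\prod_{j=1}^MP_{k_j}(z_j)^{d_j}=Z(z_1,\dots,z_M):=\cI\Big[\exp\Big(\sum_{j=1}^Mz_j\,\delta_j\av t-\tfrac12\av{t^2}_M\Big)\Big].
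\end{equation}
At each step the function being integrated is regular and the integral converges absolutely.
\end{thm}

\begin{proof}
We first replace the Gaussian by a polynomial $G$ in the power sums $p_n=\av{t^n}$, $n\ge1$. Consider (\ref{T}) for an arbitrary configuration of total charge $-\theta k$. Expanding the logarithm of the first equation in (\ref{prime}) at infinity shows that $p_n'-p_n$ is a universal polynomial in the sums $\sum_a\nu_at_a^l$. For a polynomial $\xi$ with formal coefficients, (\ref{gam}) gives
\[
\int e^{-\sum_a\nu_a(z-\xi(t_a))}\prod_am_{\alpha_a}(d\nu_a)=z^{dk}\exp\Big(-\frac d\theta\av{\log(1-\xi/z)}\Big).
\]
Therefore (\ref{T}) is a polynomial $TG$ in the $p_n$. It depends on $G$, $k$, $d$ and $z$, but not on the number of points or on their individual charges.

We apply this to two configurations, writing $T_j$ for the operator with data $k_j,d_j,z_j$. For $k_j$ points of charge $-\theta$, lemma \ref{ferm} and the definition of $O^{-\theta}_z$ give $O_jG=T_jG$.

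For the second configuration take the row $t^{(j-1)}$ together with a point at the origin of charge $-\theta k_j-\sum_{a<j}d_a$. This point has exponent $\alpha_0$ and does not affect the $p_n$. Since $p_1'-p_1=-\sum\nu_a$, it follows from (\ref{mod}) that $e^{z_j\av t}G$ is regular and that
\begin{equation}\label{step}
e^{-z_j\av t}\,\cI_j\big(e^{z_j\av t}G\big)=T_jG .
\end{equation}
Setting variables to zero does not change a polynomial in the $p_n$. Hence
\begin{equation}\label{poly}
(O_1\cdots O_MG)(0)=\cI\big[e^{\sum_jz_j\delta_j\av t}\,G(t^{(M)})\big],
\end{equation}
both sides being the constant term of $T_1\cdots T_MG$.

Next we show that both sides are continuous in $G$. Put $\|G\|_{\epsilon,b}=\sup_{S_\epsilon}e^{-b\|t\|}|G|$. On the contours, $|e^{-z_j\sum\nu_a}|\le e^{-c\sum|\nu_a|}$ with $c>0$, and $\|t'\|\le\|t\|+\sum|\nu_a|/|d_j|$. By lemma \ref{est}, for small $b>0$ the left side of (\ref{step}) has $\|\cdot\|_{\epsilon,2b}$ norm at most $C\|G\|_{2\epsilon,b}$ whenever $e^{z_j\av t}G$ is regular. The same bound holds for $O_j$ on strips about $(i\R)^{k_j}$, by (\ref{range}) and Cauchy's estimates. It therefore suffices to approximate $e^{-p_2/2}$ by polynomials in $p_2$, in the norms $\|\cdot\|_{1,b}$ of both settings at once.

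In both settings $p_2=\sum_a(\sqrt{d_a}\,t_a)^2$, and the numbers $\sqrt{d_a}\,t_a$ have bounded imaginary parts. Hence $|\im\sqrt{p_2}|\le C$ and $|p_2|^{1/2}\le C\|t\|$. For $b'>0$ consider the Banach space of functions on $\{y:|\im\sqrt y|\le C\}$ with norm $\sup e^{-b'|y|^{1/2}}|f(y)|$.

The map $\sigma\mapsto\cos(\sigma\sqrt y)$ is holomorphic from the strip $|\im\sigma|<b'$ into this space. For $|\sigma|<b'$ its Taylor series converges in norm, so its values lie in the closure of the polynomials. By analytic continuation the same is true throughout the strip. For real $\sigma$ the norm is at most $e^{C|\sigma|}$, so we may average over a standard Gaussian $\sigma$. This shows that $e^{-y/2}$ lies in that closure.

Passing to the limit in (\ref{poly}) and using (\ref{chain}) gives (\ref{Z}). Regularity survives the limit by lemma \ref{est}.
\end{proof}

As an example take $M=2$ and $(d_1,d_2)=(-\theta,1)$. In terms of the monic Hermite polynomials ${\rm He}_l$ for the weight $e^{-x^2/2}$, the theorem says that for $k\le l$
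\[
\E\,\frac{P_l(z)}{P_k(w)^\theta}=\int\Big({\rm He}_l(z)-\frac\nu\theta\,{\rm He}_{l-1}(z)\Big)e^{-w\nu+\nu^2/(2\theta)}\,m_{\theta k}(d\nu).
\]

Now let $\theta=p/q$ with $p,q$ positive integers. Call the charges \emph{balanced} if they form $r$ consecutive blocks, each having $p$ charges $1$ and $q$ charges $-\theta$. For a function $Z$ of the corresponding $M=r(p+q)$ variables, define $\nabla Z(w_1,\dots,w_r)$ as follows: differentiate once in one variable of charge $1$ from each block, and then set all variables of block $l$ equal to $w_l$.

\begin{thm}\label{corr}
Let $\beta=2p/q$ and $1\le n_1\le\dots\le n_r$. Let $Z$ be the integral (\ref{Z}) with balanced charges and with $k_j=n_l$ on block $l$. The correlations of the Gaussian $\beta$ minor process are
\[
\rho_{(r)}\big(\{(n_l,x_l)\}_{l=1,\dots,r}\big)=\lim_{\eta\downarrow0}\Big(\frac i{2\pi}\Big)^r\sum_{\varepsilon\in\{\pm1\}^r}\varepsilon_1\cdots\varepsilon_r\,\nabla Z(x_1+i\varepsilon_1\eta,\dots,x_r+i\varepsilon_r\eta),
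\]
as a vague limit of measures on the set where the points $(n_l,x_l)$ are distinct. The GOE is the case $(p,q)=(1,2)$, and the GSE is the case $(p,q)=(2,1)$.
\end{thm}

\begin{proof}
Since $P_k(w)^p\,(P_k(w)^{-\theta})^q=1$, theorem \ref{main} gives
\[
\nabla Z(w_1,\dots,w_r)=\E\prod_{l=1}^r\sum_{i=1}^{n_l}\frac1{w_l-\lambda_i^{(n_l)}}
\]
whenever no $w_l$ lies on a coordinate axis. So, off the null set where some $x_l=0$, the expression under the limit is the Poisson integral of the measure $\E\bigotimes_l\sum_i\delta_{\lambda_i^{(n_l)}}$. At distinct points this measure has density $\rho_{(r)}$.
\end{proof}

\section{Scaling limits of the correlations}

\subsection{A second integral}
Rule (II) gives a formula which is restricted to the upper half plane, but whose contours can be placed near the saddle point. In this section the levels are listed in decreasing order. When $h(u)>0$ we take $\arg u\in(-\pi/6,5\pi/6)$.

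\begin{prop}\label{second}
Let $\beta>0$, $k_1\ge\dots\ge k_M\ge1$ and $\im z_j>0$. With $f_j(t)=k_j\log t+(t-z_j)^2/2$,
\[
\E\prod_{j=1}^MP_{k_j}(z_j)^{d_j}=\cJ\Big[\exp\sum_{j=1}^M\delta_j\av{f_j}\Big].
\]
The functions being integrated are regular wherever $h>0$ on the entries of charge $-\theta$.
\end{prop}

\begin{proof}
For such a row $t$ put
\[
g_t(x)=\prod_i\Big(e^{\theta x_i^2/2}\prod_a(t_a-x_i)^{d_a}\Big),\qquad x_i\in\Omega=\{u:|\re u|<\epsilon,\ \im u<\epsilon\}.
\]
Here $\epsilon$ is so small that $\sup_\Omega h$ is less than the values of $h$ on $\ell_{-\theta}$ and on the entries of charge $-\theta$. Then $g_t$ belongs to the space $H^\infty$ of bounded holomorphic functions of $x$. We claim that, with $d=d_j$,
\begin{equation}\label{swap}
O^d_zg_t=e^{-\av{(t-z)^2/2}}\,\cJ_j\big(e^{\av{(t'-z)^2/2}}g_{t'}\big).
\end{equation}

By (\ref{mod}), the function to which $\cD$ is applied on the right can be replaced by
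\begin{equation}\label{integrand}
g_t(x)\exp\Big(\frac d2(\gamma-z)^2-\sum_a\nu_a\Big)\prod_i(-R(x_i))^d .
\end{equation}
After $\cD$ has acted, the only possible singularities are simple poles at $t_a=x_i$ with $d_a=1$, and $g_t$ cancels them. So the integrand is regular as a function with values in $H^\infty$. Its norm is at most a polynomial in $|\gamma|$ and the $|\nu_a|$ times the exponential factor, so the integral converges in norm.

To prove (\ref{swap}) we may take $x$ in general position. Write $\mu_i$ for the variables in (\ref{T}), and $\mu=\sum_i\mu_i$. Using lemma \ref{ferm} when $d=1$,
\[
\frac{O^d_zg_t(x)}{g_t(x)}=\int\exp\Big(-z\mu-\frac{\mu^2}{2d}+\sum_i\mu_ix_i\Big)\prod_a\Big(1+\sum_i\frac{\mu_i}{d(t_a-x_i)}\Big)^{-\alpha_a}\prod_im_{-d}(d\mu_i).
\]
Insert $e^{-z\mu-\mu^2/(2d)}=c_d\int_{\ell_d}e^{d(\gamma-z)^2/2-\gamma\mu}d\gamma$, and represent the $a$-th factor by (\ref{gam}) with variable $\nu_a$. The dependence on $\mu_i$ becomes $e^{\mu_iR(x_i)}$, and integrating over the $\mu_i$ gives (\ref{integrand}).

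For $d=1$ the $\mu_i$ integrals are derivatives at zero, so the interchange is justified. For $d=-\theta$ we first rotate the ray of the $\mu_i$ from $-\pi/2$ to $-\pi/3$. This is permitted because $e^{\mu^2/(2\theta)}$ decays throughout, and $h(\zeta_i)\le\max_lh(x_l)$ by (\ref{range}). Now $\mu_i$ and $\nu_a$ both have argument $-\pi/3$, and for like $a$
\begin{equation}\label{pos}
\re\big(\mu_i(\gamma-x_i)\big)=|\mu_i|\,h(\gamma-x_i),\qquad
\re\frac{\mu_i\nu_a}{d(t_a-x_i)}=\frac{|\mu_i\nu_a|\,h(t_a-x_i)}{\theta|t_a-x_i|^2}\ge0 .
\end{equation}
Thus the multiple integral converges absolutely, and (\ref{swap}) follows.

Finally use (\ref{chain}) with the order of the indices reversed. Its initial function is $g_t$ for the empty row. Apply (\ref{swap}) at each stage. The operations still to be performed make up a bounded functional on $H^\infty$, so they commute with $\cJ_j$ and preserve regularity. Setting $k_j-k_{j+1}$ variables to zero, where $k_{M+1}=0$, produces the factor $\exp((k_j-k_{j+1})\av{\log t}_j)$. The product of these factors is $\exp\sum_jk_j\delta_j\av{\log t}$.
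\end{proof}

\subsection{Soft edge scaling}
Fix $\tau_1\le\dots\le\tau_M$ and numbers $\omega_j$ with $\im\omega_j>0$. Set
\[
k_j=\lfloor N-2\tau_jN^{2/3}\rfloor,\qquad z_j=2\sqrt{k_j}+N^{-1/6}\omega_j,\qquad
\varphi_j(y)=\frac{(y+\tau_j)^3}3-\omega_j(y+\tau_j).
\]

\begin{thm}\label{edge}
Let $\beta>0$ and $\kappa=\frac M6+\frac1{3\theta}\sum_{a<b}d_ad_b$. Locally uniformly in $\omega$,
\[
\lim_{N\to\infty}N^{-\kappa}\,\E\prod_{j=1}^Me^{-d_jf_j(\sqrt{k_j})}P_{k_j}(z_j)^{d_j}
=\cA(\omega):=\cJ\Big[\exp\sum_{j=1}^M\delta_j\av{\varphi_j}\Big],
\]
where $\ell_1=\{\re y=A\}$, $\ell_{-\theta}=\{h(y)=A\}$ and $A$ is any sufficiently large number.
\end{thm}

\begin{proof}
In proposition \ref{second} substitute $\sqrt N+N^{1/6}y$ for $\gamma$ and for the entries, and scale each $\nu_a$ by $N^{1/3}$. Rule (II) keeps its form, and the measures supply the factor $N^\kappa$. We choose the lines so that they become those in the statement. The normalised exponents are
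\[
\varphi^N_j(y)=f_j(\sqrt N+N^{1/6}y)-f_j(\sqrt{k_j}).
\]
With $\eta=N^{-1/3}$ and $H(y)=N(\log(1+\eta y)-\eta y+\eta^2y^2/2)$ we have
\[
\varphi_j^N(y)=H(y)+(k_j-N)\big(\log(1+\eta y)-\eta y\big)+\big(\eta(\sqrt N-\sqrt{k_j})^2-\omega_j\big)y+{\rm const}.
\]
Since $\varphi_j^N$ vanishes at a point tending to $-\tau_j$, it follows that $\varphi_j^N\to\varphi_j$ locally uniformly. Take $A\ge2$. On the strips defining $S_1$ we have $|1+u\eta y|\ge1/2$ for $0\le u\le1$. Hence $|\varphi^N_j-H|\le C_0(1+|y|^2)$ there, with $C_0$ independent of $A$ and $N$.

Next we bound $H$, using $H'(y)=y^2/(1+\eta y)$. Let $|a-A|<1$. Along $y=a+is$ and $y=e^{-\pi i/6}(s+ia)$ respectively,
\[
\frac{d}{ds}\re H=-\frac{s(2a+\eta|y|^2)}{|1+\eta y|^2},\qquad
\frac{d}{ds}\re H=\frac{2as+\eta|y|^2(s+\sqrt3\,a)/2}{|1+\eta y|^2}.
\]
Suppose $|s|\ge4a$ and $\eta\le1/(8a)$. As $|1+\eta y|^2\le2+2\eta^2|y|^2$, after division by $s$ the first expression is at most $-a$ and the second is at least $a$. So on the strip about $\ell_d$, for large $N$,
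\[
d\cdot\re H(y)\le C_A-cA|y|^2,
\]
where $c>0$ depends only on $\theta$.

Write $|y|_2^2=\sum_a|y_a|^2$. The weight $\exp\av{\varphi^N_M}$ of the last row is thus $O(e^{-(cA-C_1)|y|_2^2})$. The weights $\exp\av{\varphi^N_j-\varphi^N_{j+1}}$ of the other rows are $O(e^{C_1|y|^2_2})$. Here $C_1$ does not depend on $A$.

Under rule (II), the sum of the squares of the entries of charge $d$ increases by $\gamma^2-2\sum\nu_a/d$. Dividing by the square of the direction of $\ell_d$ and taking real parts gives
\[
|y'|_2^2\ge|y|_2^2+|\gamma|^2+\frac2{|d|}\sum_a|\nu_a|-C_A .
\]
By lemma \ref{est}, for regular $F$ and $b>1$,
\begin{equation}\label{gauss}
\sup_{S_\epsilon}e^{(b-1)|y|_2^2}|\cJ_jF|\le C\sup_{S_{2\epsilon}}e^{b|y|_2^2}|F| .
\end{equation}
A uniform Gaussian bound, together with locally uniform convergence, implies convergence in these norms after $b$ is decreased by $1$. If $cA>M(C_1+2)$ we can therefore pass to the limit through all $M$ steps. The limiting functions are regular by lemma \ref{est}.
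\end{proof}

For example, when $M=2$ and $d_1=d_2=1$ one finds
\[
\cA=\frac{2\pi}{\Gamma(2/\beta)}\int_0^\infty\nu^{2/\beta-1}e^{-(\tau_2-\tau_1)\nu}{\rm Ai}(\omega_1+\nu)\,{\rm Ai}(\omega_2+\nu)\,d\nu ,
\]
which for $\beta=2$ is a multiple of the extended Airy kernel.

By \cite[Theorems 1.4 and 1.5]{GXZ}, the scaled points $a^N_i(\tau)=N^{1/6}(\lambda_i^{(k)}-2\sqrt k)$, with $k=\lfloor N-2\tau N^{2/3}\rfloor$, converge jointly in distribution. The limit $a_i(\tau)$ is the Airy$_\beta$ line ensemble at time $2\tau$, and $\sum_ie^{sa_i(\tau)}$ has finite moments for every $s>0$.

\begin{cor}\label{mom}
Let $\beta$ be rational and $\sigma_1\le\dots\le\sigma_r$. Form $\cA$ with balanced charges and with $\tau_j=\sigma_l$ on block $l$. For $\im w_l>0$,
\[
\E\prod_{l=1}^rX^\beta_{\sigma_l}(w_l)=(-1)^r\,\partial_{w_1}\cdots\partial_{w_r}\nabla\cA(w_1,\dots,w_r).
\]
\end{cor}

\begin{proof}
Balanced charges satisfy $\sum d_j=0$ and $\sum d_j^2=\theta M$, so $\kappa=0$. Differentiating in theorem \ref{edge} shows that the right side is the limit of
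\[
\E\prod_l\Big(N^{-1/3}+\sum_i(w_l-a_i^N(\sigma_l))^{-2}\Big).
\]
By \cite[Theorem 1.1]{BMP}, for $0<\eta\le\eta_0$ the Stieltjes transform of the empirical law of $\lambda^{(k)}/\sqrt k$ at $2+i\eta$ differs from that of the semicircle by $O(1/(k\eta))$ in every $L^n$. Taking imaginary parts gives, for $L\ge1$,
\begin{equation}\label{tail}
\limsup_{N\to\infty}\Big\|\sum_i\frac1{a_i^N(\tau)^2+L^2}\Big\|_{L^n}\le C_nL^{-1/2}.
\end{equation}
This controls the contribution of the points below $-L$ and gives uniform integrability, so the moments converge.
\end{proof}

These moments determine the limiting correlations. Indeed, multiply the $r$-th moment measure by $\prod_l(i-x_l)^{-2}$, which makes it finite. The derivatives at $w_l=i$ give its integrals against all polynomials in the $(i-x_l)^{-1}$. Hence they give its integrals against $\exp(-i\sum s_lx_l)$ for $s_l\ge0$, these being bounded pointwise limits of such polynomials. The latter integrals are boundary values of the Laplace transform, which is holomorphic in a product of right half planes.

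\subsection{Two levels}
Suppose $\tau_j=0$ for $j\le n$ and $\tau_j=\tau\ge0$ for $j>n$. For a function $F$ of the last row put
\[
\Lambda F=\cJ\Big[F\exp\sum_j\delta_j\av{y^3/3-\omega_jy}\Big],
\]
the array being built from the indices $1,\dots,n$. Define $\Lambda'$ similarly from the indices $M,M-1,\dots,n+1$. Then $\cA_1=\Lambda1$ and $\cA_2=\Lambda'1$ are the limits for the two levels taken separately.

For rows $t,s$ with charges $d_a,d'_b$ put
\[
K(t,s)=\prod_{a,b}(t_a+s_b)^{-d_ad'_b/\theta}.
\]
Unequal charges contribute the exponent $1$. So $K$ is holomorphic where the entries of charge $1$ have positive real part and the others have $h>0$.

\begin{prop}
One has $\cA=\Lambda_t\Lambda'_s\,K(t+\tau,s)$. If each of the two groups has total charge zero then, with $\partial=\sum_j\partial/\partial\omega_j$ and locally uniformly in $\omega$,
\[
\cA=\cA_1\cA_2+\frac{\partial\cA_1\,\partial\cA_2}{\theta\tau^2}+O(\tau^{-3}),\qquad\tau\to\infty .
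\]
In particular (\ref{i2}) holds for rational $\beta$.
\end{prop}

\begin{proof}
For $\varphi(y)=y^3/3-\omega_jy$ let $\cE_jF=e^{-\av\varphi}\cJ_j(e^{\av\varphi}F)$, the step adjoining an entry of charge $d=d_j$. A superscript shows the row on which it acts. By (\ref{mod}), a step on $t$ increases $\av\varphi$ by $d\cdot\varphi(\gamma)-\sum\nu_a(t_a+\gamma)$. It multiplies $K$ by $\prod_b(-R(-s_b))^{-\alpha'_b}$, where $\alpha_b'=d\,d_b'/\theta$. As with (\ref{integrand}), the poles that arise are simple and are cancelled by zeros of $K$, so the integrand is regular. By (\ref{gam}), $\cE_j^tK/K$ equals
\begin{multline*}
c_d\int_{\ell_d}d\gamma\,e^{d\cdot\varphi(\gamma)}\int\prod_am_{\alpha_a}(d\nu_a)\prod_bm_{\alpha'_b}(d\mu_b)\\
\times\exp\Big(-\sum_a\nu_a(t_a+\gamma)-\sum_b\mu_b(s_b+\gamma)-\sum_{a,b}\frac{\nu_a\mu_b}{d(t_a+s_b)}\Big).
\end{multline*}
This converges absolutely as in (\ref{pos}), and does not depend on $A>0$ by Cauchy's theorem. It is symmetric in $t$ and $s$, so $\cE^t_jK=\cE^s_jK$.

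Let $V_j$ be the space of holomorphic functions $F(s)$ on $S_1$ with $e^{-|s|_2^2}F$ bounded, for which every integrand in $\cE^s_M\cdots\cE^s_{j+1}F$ is regular. By (\ref{gauss}) and lemma \ref{est}, $V_j$ is a Banach space on which this functional is bounded, once $A$ exceeds a threshold independent of $\tau$. We claim that $K(t,\cdot)\in V_j$ and
\begin{equation}\label{ex}
\cE^t_{j+1}\cdots\cE^t_M1=\cE^s_M\cdots\cE^s_{j+1}K(t,s).
\end{equation}
For $j=M$ both sides equal $1$. Given the claim for $j$, apply $\cE_j^t$. It acts on the $V_j$-valued holomorphic function $K(t,\cdot)$ by derivatives and a norm convergent integral. It therefore commutes with the functional, and produces $\cE_j^sK\in V_j$. This is the claim for $j-1$. The case $j=n$, with $t$ shifted by $\tau$, gives the first assertion.

The lines on the two sides of (\ref{ex}) may be chosen independently. So $\Lambda'_sK$ does not depend on $A$, and for the same reason neither does $\Lambda_tK$. The two functionals commute by Fubini's theorem, since the Hahn--Banach theorem represents each by a measure. Thus $A$ may be kept fixed as $\tau\to\infty$.

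For neutral groups we have on the strips
\[
K(t+\tau,s)=1+\frac{\av t\av s}{\theta\tau^2}+O\big(\tau^{-3}(1+\|t\|+\|s\|)^C\big).
\]
This is Taylor's theorem when $\|t\|+\|s\|\le\tau/2$, and follows from the polynomial growth of $K$ otherwise. Inserting $\av t$ in $\Lambda$ amounts to applying $-\partial$, and similarly for $\Lambda'$. This proves the expansion, and corollary \ref{mom} then gives (\ref{i2}).
\end{proof}

\subsection{Duality}
A reflection of the plane exchanges the two lines in theorem \ref{edge}, and so exchanges the two kinds of charge.

\begin{thm}
The identity (\ref{i3}) holds for all $\beta>0$ and $0<\arg w_l<2\pi/3$.
\end{thm}

\begin{proof}
Take all $\tau_j=0$, replace $\theta$ by $1/\theta$, and put
\[
\tilde d_j=-d_j/\theta,\qquad\tilde y=\theta^{1/3}e^{\pi i/3}\,\bar y,\qquad
\tilde\nu=\theta^{-1/3}e^{-\pi i/3}\,\bar\nu,\qquad\tilde\omega=\theta^{2/3}e^{2\pi i/3}\,\bar\omega .
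\]
These substitutions preserve the exponents $\alpha_a$, the ratios $d/d_a$ and the form of rule (II). They exchange the two rays and the two lines, with $A$ replaced by $\theta^{1/3}A$. Moreover $\tilde d_j(\tilde y^3/3-\tilde\omega\tilde y)$ is the complex conjugate of $d_j(y^3/3-\omega y)$. Hence
\[
\overline{\cA_\beta(\omega)}=C\,\cA_{4/\beta}(\tilde\omega)
\]
with $C$ independent of $\omega$. In the stated sector both $\omega_j$ and $\tilde\omega_j$ lie in the upper half plane.

Let $\beta$ be rational and the charges balanced. The dual charges are then balanced too. Both integrals equal $1$ when $\omega$ is constant on blocks, so $C=1$. Now differentiate as in corollary \ref{mom}. A variable of charge $1$ has dual charge $-1/\theta$, so each block contributes the factor
\[
-\theta^{-1}(\theta^{2/3}e^{2\pi i/3})^2=\theta^{1/3}e^{\pi i/3}.
\]
Taking complex conjugates gives (\ref{i3}).

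It remains to show that the moments are continuous in $\beta$. By \cite{RRV}, the numbers $-a_i(0)$ are distributed as the eigenvalues $E_1\le E_2\le\cdots$ of $-d^2/dx^2+x+\sigma W'(x)$ on the half line. Here $W$ is a Brownian motion, $\sigma=2/\sqrt\beta$, and the form domain does not depend on $\sigma$. Use the same $W$ for all $\sigma$. Each sum $E_1+\dots+E_n$ is an infimum of affine functions of $\sigma$, and so is concave. In particular each $E_i$ is continuous.

Let $f_L(E)=(L+E)^{-2}$ for $E\ge0$, continued by its tangent line for $E<0$. This function is convex and decreasing, and
\[
\frac1{2(E^2+L^2)}\le f_L(E)\le\frac1{E^2+L^2}+\frac{2e^{-E}}{L^2},\qquad L\ge1.
\]
By concavity of the partial sums and weak majorisation, on any compact interval of $\sigma$ the sum $\sum_if_L(E_i)$ is at most the sum of its values at the two endpoints. At the endpoints it is $O(L^{-1/2})$ in every $L^n$, by (\ref{tail}), Fatou's lemma and the exponential moments quoted above. So the bound (\ref{tail}) holds for the limiting process locally uniformly in $\beta$, and continuity of the moments follows.
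\end{proof}

\end{document}
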